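\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[centertags]{amsmath}
\usepackage[colorlinks=true]{hyperref}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\CC{{\mathbb C}}
\def\TT{{\mathbb T}} \def\DD{{\mathbb D}} \def\Sp{{\mathbb S}}
\def\cC{\mathcal{C}} \def\cD{\mathcal{D}} \def\cE{\mathcal{E}} \def\cN{\mathcal{N}}
\def\cR{\mathcal{R}} \def\cU{\mathcal{U}} \def\cV{\mathcal{V}} \def\cW{\mathcal{W}}
\def\sx{\mathsf{x}} \def\sy{\mathsf{y}} \def\st{\mathsf{s}}
\def\su{\mathsf{u}} \def\sv{\mathsf{v}}
\def\bu{\mathbf{u}} \def\bw{\mathbf{w}} \def\ii{\mathrm{i}}

\newtheorem*{teo*}{Main Theorem}
\newtheorem*{teo1*}{Main Theorem (first version)}
\newtheorem*{criterion}{Wandering Point Criterion}
\newtheorem{teo}{Theorem}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
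\theoremstyle{remark}
\newtheorem{obs}{Remark}

\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\interior}{Int}
\DeclareMathOperator{\Lip}{Lip}

\title{Generic attractors need not be robustly transitive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bonatti, Crovisier, Gourmelon and Potrie showed that a robustly isolated chain-recurrence class of saddle type may lose its transitivity for a dense set of perturbations. They asked whether the attractors of a $C^1$-generic diffeomorphism are always robustly transitive. We show that they are not.

On every closed manifold of dimension at least $17$ we construct a $C^1$-open set of tame diffeomorphisms having an attracting chain-recurrence class. Generically this class is transitive, but for a dense set of diffeomorphisms it contains wandering points.
\end{abstract}

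\maketitle

\section{Introduction}

A hyperbolic attractor keeps its topological dynamics under perturbation, and in particular it remains transitive. Without hyperbolicity, there are two ways of saying that an invariant compact set of a diffeomorphism $f$ of a closed manifold $M$ is a single piece of the dynamics.
\begin{itemize}
\item[--] The set may be \emph{transitive}, that is, contain a dense forward orbit. It is an \emph{attractor} if moreover it equals $\bigcap_{n\geq 0}f^n(U)$ for some neighborhood $U$. It is \emph{robustly transitive} if it is the maximal invariant set of a neighborhood, and if this maximal invariant set is transitive for every diffeomorphism $C^1$-close to $f$.
\item[--] The set may be a \emph{chain-recurrence class} in the sense of Conley~\cite{Co}, that is, a maximal set any two points of which are joined by $\eps$-pseudo-orbits for all $\eps>0$. The class is \emph{robustly isolated} if it has a neighborhood whose chain-recurrent points form exactly one class, for every diffeomorphism $C^1$-close to $f$. When all the classes are robustly isolated, $f$ is \emph{tame}.
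\end{itemize}

Bonatti and Crovisier~\cite{BC} proved that, for $f$ in a dense $G_\delta$ subset of $\Diff^1(M)$, every class containing a periodic orbit is the homoclinic class of that orbit, hence is transitive. They asked whether the isolated classes of generic diffeomorphisms are robustly transitive. Bonatti, Crovisier, Gourmelon and Potrie~\cite{BCGP} found a counterexample: a robustly isolated class which has an isolated point for a dense set of diffeomorphisms. Their mechanism needs both stable and unstable manifolds to leave the class, so it cannot occur in an attractor. They left the following problem.

\begin{quest}[\cite{BCGP}, question 3 of the arXiv version]\label{q.attractor}
Are all the attractors of a $C^1$-generic diffeomorphism robustly transitive?
\end{quest}

Later results pointed towards a positive answer. Crovisier and Yang~\cite{CY} proved that singular hyperbolic attractors are robustly transitive for an open and dense set of $C^1$ vector fields. Crovisier and Potrie~\cite{CP} recently proved that, in an open and dense subset of the partially hyperbolic diffeomorphisms with one-dimensional center, the absence of a proper trapping region implies robust transitivity. We show that the answer to question~\ref{q.attractor} is nevertheless negative.

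\begin{teo1*}
If $\dim(M)\geq 17$, there is a non-empty open subset of $\Diff^1(M)$ whose generic elements have an attractor which is not robustly transitive.
\end{teo1*}

Sinks cannot be used to break the transitivity, since the attracting set has to remain a single class under every perturbation. We break it with wandering points. The full statement is the following.

\begin{teo*}
Let $M$ be a closed manifold with $\dim(M)\geq 17$. There are a non-empty open set $\cU\subset\Diff^1(M)$, a dense subset $\cD\subset\cU$ and a compact set $U\subset M$, mapped into its interior by each $f\in\cU$, such that $\cC_f:=\bigcap_{n\geq0}f^n(U)$ has the following properties.
\begin{itemize}
\item[(I)] \emph{Robust chain-transitivity}: $\cC_f$ is a chain-recurrence class for all $f\in\cU$.
\item[(II)] \emph{Wandering points}: if $f\in\cD$, then $\cC_f$ contains a point which is wandering for $f$. In particular $\cC_f$ is not transitive.
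\item[(III)] \emph{Partial hyperbolicity}: for all $f\in\cU$, there is a partially hyperbolic splitting $E^{ss}\oplus E^c\oplus E^{uu}$ over $\cC_f$, with $\dim E^c=14$ and $\dim E^{uu}=1$.
\end{itemize}
Moreover:
\begin{itemize}
\item[(1)] $\cC_f$ contains a hyperbolic fixed point whose stable manifold is dense in $U$. For generic $f\in\cU$, the set $\cC_f$ is the homoclinic class of this point, hence is an attractor.
\item[(2)] The other chain-recurrence classes of $f\in\cU$ are finitely many hyperbolic basic sets, and $f$ is tame.
\end{itemize}
\end{teo*}

\begin{obs}
The isolated points of~\cite{BCGP} are nonwandering. Here recurrence fails in a stronger way: the equality between the nonwandering and the chain-recurrent sets, which is generic by~\cite{BC}, does not hold on an open and dense set of tame diffeomorphisms. On the other hand, the example of~\cite{BCGP} exists in dimension $3$, has a one-dimensional center and is obtained by $C^\infty$-small perturbations. We do not obtain these three features for attractors. The number $17$ has not been optimized.
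\end{obs}

Let us explain the construction. We first reduce the problem to one about the inverse $g$ of the dynamics in a central leaf. Section~\ref{s.mechanism} gives the precise form of the next statement.

\begin{criterion}
Assume that, robustly, a region $A$ contains no trapping region of $g$, apart from those whose orbits all escape. Assume also that, densely, a smaller region contains the forward orbit of a wandering open set, not all of whose points escape. Then $g^{-1}$ can be inserted into an attracting set which satisfies (I) and (II).
\end{criterion}

We obtain the wandering open set near a homoclinic tangency. As in the work of Colli and Vargas~\cite{CV} and of Kiriki and Soma~\cite{KS}, it returns to the tangency after longer and longer times. The difficulty is that such a construction can usually be closed up by keeping the return time constant, and this creates a trapping region. So we need a robust reason for the return times to \emph{increase}.

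The reason is topological. The dynamics expands a five-dimensional volume, so that each open set is stretched along an arc which leaves the recurrent part. At each return this arc is wound once around a circle. The winding is doubled at each passage near a saddle until the next return, and then halved at each passage until the following one. At that moment the arc can stay in $A$ only if it has been unwound. This forces the second stay near the saddle to be longer than the first.

The other tools are classical. We use a blender~\cite{BD}, complex eigenvalues to exchange directions as in~\cite{BDP}, and a skew product over the solenoid as in~\cite{GI}.

The old portions of the arcs are discarded by letting them escape. This uses the fact that the attractor is a proper subset of $M$, and we cannot answer the following.

\begin{quest}
Is every $C^1$-generic transitive diffeomorphism robustly transitive?
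\end{quest}

\section{A mechanism for having wandering points in an attracting class}\label{s.mechanism}

\subsection{Preliminaries}\label{ss.prelim}
We put $\TT=\RR/\ZZ$ and write $|t|$ for the distance from $t\in\TT$ to $0$. An open set $V$ is a \emph{trapping region} of $f$ if $f(\overline V)\subset V$. It is \emph{wandering} if $f^k(V)\cap V=\emptyset$ for all $k\geq1$. Besides the stable manifold theorem and the graph transform, we use the following results.
\begin{itemize}
\item[--] If a fixed point $P$ cannot be joined to $x$ by $\eps$-pseudo-orbits for all $\eps>0$, then some trapping region contains $P$ and not $x$, see~\cite{Co}.
\item[--] A compact normally hyperbolic invariant manifold persists under $C^1$-perturbations, together with its local unstable manifold and the strong unstable fibration of the latter~\cite{HPS}.
\item[--] \emph{Franks' lemma}~\cite{Fr}: a small change of the derivative over a finite set is realized by a $C^1$-small perturbation. The perturbation is supported arbitrarily close to the set, does not change the images of its points, and is affine in charts near them. The bounds do not depend on the set.
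\item[--] Every smooth diffeomorphism is isotopic, by a $C^0$-small isotopy, to one which satisfies Axiom A and the strong transversality condition~\cite{Sh,SS}.
\end{itemize}

\subsection{Description of the mechanism}
Let $\Sp=\RR^n\cup\{\infty\}$ be the $n$-sphere and let $F'\subset\interior F$ be two compact convex bodies of $\RR^n$. Let $g_0$ be a smooth orientation-preserving diffeomorphism of $\Sp$ with $g_0^{-1}(F)\subset\interior F'$. Thus an orbit which leaves $F$ never comes back. Let $A',A$ be closed subsets of $\Sp$ such that
$$A'\subset\interior A,\qquad \Sp\setminus F'\subset A,\qquad A\neq\Sp.$$
We assume that $g_0$ has a $C^1$-neighborhood $\cV$ with the following two properties.
\begin{itemize}
\item[(H1)] If $g\in\cV$ and $O\subset A$ is a trapping region of $g$, then every point of $O$ has a forward iterate outside $F$.
\item[(H2)] Each $g$ in a dense subset of $\cV$ has a wandering open set $B$ such that $g^k(B)\cap F\subset A'$ for all $k\geq0$, and such that the forward orbit of some point of $B$ stays in $F$.
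\end{itemize}

\begin{prop}\label{p.mechanism}
Under (H1) and (H2), the conclusions of the Main Theorem hold, with $\dim E^c=n$, on every closed manifold $M$ of dimension $d\geq n+3$.
\end{prop}

\subsection{A skew product over the solenoid}
Choose a closed ball $F_1\subset\interior F'\setminus A$, with center $c_0$. For $c\in F'$ let $k_c(y)=c+\delta(y-c_0)$. We fix $\delta\in(0,\frac12)$ so small that $k_c(F)\subset\interior F$, that $k_{c_0}(F)\subset F_1$, and that no $k_c(F)$ meets both $A'$ and $\Sp\setminus\interior A$. Let $\cE\subset F'$ be a finite set such that the sets $k_c(\interior F_1)$, $c\in\cE$, cover $F'$. We also fix an isotopy from $g_0^{-1}|_F$ to $k_{c_0}$ among the embeddings of $F$ into $\interior F'$.

Let $K$ be a large odd integer, $\eps=\frac1{10K}$, and
$$Z=(\TT\times F')\setminus\big((-\tfrac\eps2,\tfrac\eps2)\times\interior A\big).$$
There is a smooth loop $(\varphi_t)_{t\in\TT}$ of embeddings $F\to\interior F$ such that:
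\begin{itemize}
\item[(S1)] $\varphi_t=g_0^{-1}$ for $|t|\leq\eps$, and $\varphi_t(F)\subset\interior F'$ for $|t|\leq\frac1{2K}$;
\item[(S2)] $\varphi_t$ is a contraction $k_{c(t)}$ for $|t|\geq\frac1{4K}$;
\item[(S3)] $\varphi_{j/K}(F)\cap A'=\emptyset$ for $0<j<K$;
\item[(S4)] each point of $Z$ has the form $(Kt,\varphi_t(y))$ with $|t|>\frac1{2K}$ and $y\in\interior F_1$.
\end{itemize}
Indeed, run the isotopy on $\eps\leq|t|\leq\frac1{4K}$. Reserve for each $c\in\cE$ three consecutive intervals $[\frac jK,\frac{j+1}K]$ not containing $0$, and put $c(t)=c_0$ outside the interiors of these blocks. If $k_c(F)\cap A'=\emptyset$, let $c(t)=c$ on the whole middle interval. Otherwise $k_c(F)\subset\interior A$. In that case let $c(t)=c$ on the part of the middle interval where $|Kt|\geq\frac\eps2$, and $c(t)=c_0$ at its endpoints.

Let $\DD$ be the closed unit ball of $\CC\times\RR^{d-n-3}$. On a neighborhood of $U=\TT\times\DD\times F$ we define
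$$f_0(t,\zeta,y)=\big(Kt,\ (\tfrac12e^{2\pi\ii t},0)+\kappa\, O_t\zeta,\ \varphi_t(y)\big),$$
where $\kappa>0$ is small and $(O_t)$ is a loop of rotations, equal to the identity for $|t|\leq\eps$. The maps $\varphi_t$ range in a compact family which does not depend on $K$. So for $K$ large and $\kappa$ small, $f_0$ is a partially hyperbolic embedding of $U$ into $\interior U$. This gives (III).

We view $U$ as a tubular neighborhood of a circle in a chart of $M$. As $d\geq4$, the orientation-preserving embeddings of $U$ in the chart form two isotopy classes, distinguished by the framing of the circle. For a suitable loop $(O_t)$, the map $f_0$ is therefore isotopic to the inclusion, and it extends to a diffeomorphism of $M$.

We now modify the extension. Let $f_1=\psi_1\circ f_0$ satisfy Axiom A and strong transversality, where $(\psi_s)$ is a $C^0$-small isotopy. Cutting off the isotopy gives a diffeomorphism $\psi$, supported in $\interior U$, which equals $\psi_1$ near $f_0(U)$. The diffeomorphism $\psi^{-1}\circ f_1$ equals $f_0$ near $U$, and equals $f_1$ near the orbits which avoid $U$. We rename it $f_0$. Its classes outside $U$ are finitely many hyperbolic basic sets, and they are robustly isolated. Hence property (2) will follow from (I).

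Fix a compact set $F''\subset\interior F$ whose interior contains $F'$ and all the $\varphi_t(F)$. Put $U_1=U\cap\{|t|\geq\frac1{3K}\}$. Every $f$ in a small $C^1$-neighborhood $\cU$ of $f_0$ has the following properties.

\begin{description}
\item[Strong stable discs] Each $x\in\TT\times\DD\times F''$ lies in a strong stable disc $W^{ss}(x)$. This is a graph over $\DD$, uniformly $C^1$-close to a constant one. The map $f$ sends $W^{ss}(x)$ into $W^{ss}(f(x))$.
\smallskip

\item[Stable hypersurfaces] By (S2), if the forward orbit of $x$ stays in $U_1$, then the stable set of $x$ contains a graph over $\DD\times F$ which is close to a fiber $\{t=\text{const}\}$. This applies to the hyperbolic fixed point $P$ near $t=\frac12$.

A cone field $\|(v_\zeta,v_y)\|\leq C|v_t|$ is invariant, and $v_t$ is expanded in it. So the iterates of a curve tangent to this cone field wind around $\TT$ and cross all these graphs. In particular $W^u(P)$ crosses them, and $W^s(P)$ is dense in $U$.
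\smallskip

\item[Covering] If the coordinates $(t,y)$ of $x$ belong to $Z$, then $W^{ss}(x)$ contains a point all of whose negative iterates lie in $U_1$.

Indeed, by (S4), transversality and the compactness of $Z$, the disc $W^{ss}(x)$ contains the image of a point $x'$ with $|t|>\frac1{2K}$ and $y\in F_1$. The point $x'$ again lies over $Z$. Repeating the argument gives nested discs $W^{ss}(x)\supset f(W^{ss}(x'))\supset\cdots$, and we take their intersection.
\smallskip

\item[A central sphere] On $\{|t|\leq\eps\}$ the formula for $f_0$ makes sense for all $y\in\Sp$. We extend $f|_{U\cap\{|t|\leq\eps\}}$ to a map on $[-\eps,\eps]\times\DD\times\Sp$ which is $C^1$-close to this product. Any such extension will do. Its maximal invariant set is a normally hyperbolic sphere $N$, which we identify with $\Sp$ through the coordinate $y$. The inverse of the map induced on $N$ is a diffeomorphism $g\in\cV$.
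\smallskip

\item[Projection] Let $U_0=[-\eps_0,\eps_0]\times\DD\times F''$, where $\eps_0$ is small and fixed before $\cU$. Project $U_0$ to $W^u_{loc}(N)$ along the strong stable discs, and then to $N$ along the strong unstable curves. This defines a continuous map $\pi\colon U_0\to N$, uniformly close to the coordinate $y$. It satisfies $\pi(f^{-1}(x))=g(\pi(x))$ whenever $x$ and $f^{-1}(x)$ belong to $U_0$.
\end{description}

\subsection{Proof of proposition~\ref{p.mechanism}}
It remains to prove (I) and (II). The last assertion of (1) then follows from~\cite{BC}.

\begin{proof}[Proof of (I)]
Since $W^s(P)$ is dense in $U$, each point of $\cC_f$ is joined to $P$ by $\eps'$-pseudo-orbits for all $\eps'>0$. Suppose that $P$ is not joined in this way to some point of $\cC_f$. Then a trapping region $V\ni P$ misses this point, and also its $\alpha$-limit set. Let $R$ be the compact set of points of $U$ whose forward orbit avoids $V$. The set $R\cap\cC_f$ is invariant and non-empty. A point of $U$ which is forward asymptotic to a point of $R$ belongs to $R$.

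As $W^u(P)\subset V$ crosses the stable hypersurfaces, no point of $R$ has its forward orbit in $U_1$. Taking $\alpha$-limit sets, no point of $R$ has all its negative iterates in $U_1$. By the covering property, $R$ has no point over $Z$.

Let $x\in R\cap\cC_f$. If its coordinate $y$ is not in $F'$, then $f^{-1}(x)$ satisfies $|t|\geq\frac1{2K}$ by (S1). Since $f^{-1}(x)$ is not over $Z$, its coordinate $y$ is not in $F'$ either. By induction all the negative iterates of $x$ lie in $U_1$, which is impossible. Thus $R\cap\cC_f\subset\{y\in F',\ |t|<\frac\eps2\}$, and $R\cap\cC_f\subset N$.

The sets
$$O_k=(\Sp\setminus F)\cup\{y\in F:\ g^{-k}(y)\notin\overline V\}\subset N$$
are trapping regions of $g$ which contain $R\cap\cC_f$. The compact subset $\Sp\setminus\interior A$ of $N$ lies over $Z$, so it is disjoint from $R$. Hence $O_k\subset A$ for $k$ large. But the $g$-orbits of the points of $R\cap\cC_f$ stay in $F$. This contradicts (H1).
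\end{proof}

\begin{proof}[Proof of (II)]
A $C^1$-small perturbation of $g$ extends, in a tubular neighborhood of $N$, to a $C^1$-small perturbation of $f$. So for $f$ in a dense subset $\cD\subset\cU$ we may assume that $g$ has an open set $B$ as in (H2). Let $x\in B\subset N$ have its forward $g$-orbit in $F$. Then $x\in\cC_f$. Choose a neighborhood $W\subset U_0\cap f(U)$ of $x$ in $M$ with $\pi(W)\subset B$.

We claim that if $x'\in W$ and $f^{-k}(x')\in f(U)$, then $f^{-k}(x')$ belongs to $U_0$ and its projection is $g^k(\pi(x'))$. Assume that this holds for $k$, and that $f^{-k-1}(x')\in f(U)$. The projection of $f^{-k}(x')$ lies in $g^k(B)\cap F\subset A'$. So $f^{-k}(x')$ has $t$ close to $0$ and $y$ close to $A'$. Its preimage has $t$ close to some $j/K$, and (S3) forces $j=0$. This preimage therefore belongs to $U_0$, and the claim follows by induction.

If $x'$ and $f^{-k}(x')$ both belonged to $W$ for some $k\geq1$, then $g^k(B)$ would meet $B$. Hence $W$ is wandering.
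\end{proof}

\section{Construction of the example}\label{s.example}

We now build a diffeomorphism $g_0$ which satisfies (H1) and (H2) with $n=14$.

\subsection{Construction of a diffeomorphism}
We embed $[-2,2]\times\TT^2$ in $\RR^3$. This gives coordinates
$$(Y,X,w,\alpha,\beta)\in\CC\times\CC\times[-2,2]\times\TT\times\TT$$
on a subset of $\RR^7$. We put $r=|X|$. The coordinate $Y$ selects a branch of the dynamics, $r$ measures how far an orbit is on its way out, and $\alpha,\beta$ record the windings. We first define a non-invertible model. Choose smooth functions as follows.
\begin{itemize}
\item[--] $\chi\colon\RR\to\RR$ satisfies $\chi(t+1)=\chi(t)+1$ and $0\leq\chi'\leq\frac32$, and vanishes on $[-\frac1{10},\frac1{10}]$. It also acts on $\TT$.
\item[--] $\varrho\colon[1,\infty)\to[2,9]$ is non-decreasing. It equals $2r$ near $1$, equals $\chi$ on $[2.9,5.1]$, and equals $9$ on $[5.5,\infty)$.
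\item[--] $\tau\colon[0,\infty)\to[0,1]$ equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$.
\item[--] $e\colon\TT\to\CC$ is given by $e(b)=\frac1{100}(e^{2\pi\ii\chi(b)}-1)$. Note that $e(b)\neq e(b+\frac12)$ and $|e'|<\frac1{10}$.
\end{itemize}
Let $\{a_1,\dots,a_\nu\}$ be a $\frac1{40}$-dense subset of the disc $\{r\leq\frac1{10}\}$. We use the alphabet $\{p,q,*,1,\dots,\nu\}$ and a large constant $\Lambda$. For each letter $j$ choose a smooth map $\phi_j\colon(X,w)\mapsto(X',w')$, from $\CC\times[-1,1]$ to $\CC\times[-\frac12,\frac12]$, with the following properties. Only $\phi_p$ depends on $\Lambda$.
\begin{itemize}
\item[(P1)] On $\{r\leq1\}$ the map $\phi_j$ is an embedding and $|X'|\leq2$. On $\{r\geq1\}$ one has $|X'|=\varrho(r)$. For $j=*$, the values $2$ and $\varrho(r)$ are replaced by $3$ and $\varrho(r)+1$.
\item[(P2)] $\phi_p$ has $w'=\Lambda^{-3/2}w$, with $X'=2\ii X$ for $r\leq1$ and $X'=\ii\varrho(r)X/r$ for $r\geq1$.
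\item[(P3)] $\phi_j(X,w)=(2(X-a_j),w/4)$ for $r\leq\frac12$ and $1\leq j\leq\nu$.
\item[(P4)] Near the origin, $\phi_*$ is the identity and $\phi_q(X_1,X_2,w)=(\frac12X_1,-\frac14w,\frac14X_2)$.
\end{itemize}

For $j\neq p$ choose distinct points $c_j\in\CC$ of modulus $\frac12$, and define the \emph{box}
$$Q_j=\{|Y-c_j|\leq2/\Lambda,\ |w|\leq1\}.$$
The box $Q_p$ is defined in the same way with $c_p=e(b)$, where $b\in\TT$ is either solution of $2b=\beta$. For $\Lambda$ large the boxes are disjoint, and $b$ is a well-defined smooth function on $Q_p$. On $Q_j$ we define a map $\widehat G$ by
$$Y'=\ii\Lambda(Y-c_j),\qquad (X',w')=\phi_j(X,w),$$
$$(\alpha',\beta')=\begin{cases}(2\chi(\alpha),\chi(b))&\text{if }j=p,\\ (\tau(r),\chi(\alpha))&\text{if }j=*,\\ (\chi(\alpha),\chi(\beta))&\text{otherwise.}\end{cases}$$
In the plane $X=w=\alpha=\beta=0$ it has fixed points $p=0\in Q_p$ and $q\in Q_q$. This plane also contains a point $x_*\in Q_*$ with $\widehat G(x_*)=q$.

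Let $h_1$ be a diffeomorphism of $\RR^4$, supported in the ball of radius $\frac14$, which near $0$ is
$$h_1(u)=(u_1^2-u_4,\ u_2,\ u_3+u_1u_3,\ u_1).$$
Let $h$ act on the coordinates $(Y,X)$ by $x_*+u\mapsto x_*+\Lambda^{-1}h_1(\Lambda u)$, and trivially on the others. It is supported in $\{|Y-c_*|<1/\Lambda,\ r<1\}$. The model is $G=\widehat G\circ h$, extended to a smooth map of $\RR^7$.

For $\delta>0$, the map $g_\delta(x,z)=(G(x)+\delta z,-\delta x)$ is an orientation-preserving diffeomorphism of $\RR^{14}$. From now on, $Q_j$ denotes the set of $(x,z)$ with $x$ in the previous box, $r\leq8$ and $|z|\leq1$. In the space of the twelve coordinates other than $X$, take concentric closed balls $D_0\subset\interior D_1$ such that the boxes project into $\interior D_0$. Put $F=\{r\leq8\}\times D_1$.

Let $\Xi\colon\RR^{14}\to\interior F$ be a product of two radial diffeomorphisms which is the identity on $\{r\leq7\}\times D_0$. Restrict $\Xi\circ g_\delta^{-1}$ to a ball containing $F\cup g_\delta(F)$ in its interior. By the disc theorem this restriction extends to a diffeomorphism of $\Sp$, which we call $g_0^{-1}$. Choose a convex body $F'\subset\interior F$ whose interior contains $g_0^{-1}(F)$ and $\{r\leq7\}\times D_0$.

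The set $A$ is the union of $\Sp\setminus\interior F'$ and of the points of the boxes such that
$$|\alpha|,|\beta|\leq\tfrac1{20}\ \text{ if } r<1,\qquad |\beta|\leq\tfrac1{20}\ \text{ if the box is }Q_*.$$
The set $A'$ consists of the points of the boxes $Q_j$ such that $|Y-c_j|\leq\frac3{2\Lambda}$, $|w|,|z|\leq\frac34$, and
$$|\alpha|,|\beta|\leq\tfrac1{30}\ \text{ if } r<\tfrac32,\qquad |\beta|\leq\tfrac1{30}\ \text{ if the box is }Q_*.$$

\subsection{First robust properties}\label{ss.robust}
We fix $\Lambda$ large, then $\eta>0$ small, and finally $\delta$ and the neighborhood $\cV$ of $g_0$. We require that each $g\in\cV$ satisfies $g^{-1}(F)\subset\interior F'$, and is $\eta$-close in the $C^1$-topology to $(x,z)\mapsto(G(x),0)$ on the sets $Q_j\cap\{r\leq7\}$.

We often lift $\alpha,\beta$ to $\RR$. The lifted box $\widetilde Q_p$ is then defined with $b=\beta/2$, and we use the lift of $g$ which is close to the above formulas. We write $W=(X,w,\alpha,\beta,z)$. The \emph{core} is the set $\{r\leq1,\ |\alpha|,|\beta|\leq\frac1{20}\}$. The following properties hold for all $g\in\cV$.

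\begin{description}
\item[Separation] A connected subset of $A\cap\{r\leq7\}$ which meets a box is contained in that box.
\smallskip

\item[Escape] The sets $Q_j\cap\{r\geq5.5\}$ are mapped outside $F$. For $g_0$ this holds because $\Xi^{-1}$ changes only the coordinate $X$ of their points, keeping $r\geq 5.5$, and $\varrho=9$ there.
\smallskip

\item[Radial motion] Consider a point of a box other than $Q_*$, with $r\leq7$. Let $r'$ be the radius of its image, and let $k\in\{3,4,5\}$. Then
$$r\geq1\Rightarrow r'\geq2-\eta,\qquad r\leq k+\eta\Rightarrow r'\leq k+\eta,\qquad r\geq k-\eta\Rightarrow r'\geq k-\eta.$$
In $Q_*$ the three bounds on $r'$ are increased by $1$. So an orbit in the boxes which has reached $r\geq1$ reaches $r\geq5.5$ after at most four more visits to $Q_*$.
\smallskip

\item[Expansion of $Y$] Let two points of $\widetilde Q_j\cap\{r\leq7\}$, $j\neq*$, satisfy $|\Delta W|\leq|\Delta Y|$. Then their images satisfy
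\begin{equation}\label{e.cone}
|\Delta Y'|\geq\tfrac\Lambda2|\Delta Y|,\qquad|\Delta W'|\leq10^{-3}|\Delta Y'|.
\end{equation}
Indeed, for $\widehat G$ the component $W'$ depends only on $W$, with a Lipschitz bound independent of $\Lambda$.
\smallskip

\item[Volume expansion] Consider the part of a box inside the core. For $Q_p$, keep only the sheet $|b|\leq\frac1{40}$. The other sheet is mapped to $\{|\beta|\geq\frac14\}$. On this convex set the model is $(G_j(Y,X,w),0)$, where $G_j$ is an embedding into $\RR^5$. Its Jacobian is $4\Lambda^{1/2}$ for $j=p$, and at least $\text{const}\cdot\Lambda^2$ otherwise. Hence $g$ maps a $1$-Lipschitz graph over an open subset of $\RR^5$, contained in this set, to another such graph. The volume of the domain is at least doubled.
\smallskip

\item[Fixed points] The continuation of $p$ has an invariant splitting $E_1\oplus E_2\oplus E_3\oplus E_4$, of dimensions $2,2,1,9$. The eigenvalues on $E_1$ and $E_2$ are non-real, with moduli $\lambda\approx\Lambda$ and $\mu\approx2$. The eigenvalue on $E_3$ is $\sigma\approx\Lambda^{-3/2}$, and the norm on $E_4$ is smaller than $\sigma$. Thus
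\begin{equation}\label{e.rates}
\lambda>\mu^2,\qquad\lambda\mu^2\sigma<1.
\end{equation}
The continuation of $q$ has a splitting $E^u_q\oplus E^w_q\oplus E^r_q\oplus E^z_q$, of dimensions $2,1,2,9$, with moduli close to $\Lambda,\frac12,\frac14,0$. The eigenvalues on $E^r_q$ are non-real.
\end{description}
\medskip

Let $W^u_{loc}(p)$ be the local unstable manifold of $p$, taken as a graph over $\{|Y|\leq1,\ r\leq1\}$. It carries an invariant plane field $E^{uu}$ which extends $E_1$. The local stable manifold $W^s_{loc}(q)$ carries an invariant bundle $E^{ss}$ which extends $E^r_q\oplus E^z_q$. These objects are obtained by graph transforms and cone fields, which do not require the model to be invertible. So the manifolds are $C^1$-close, and the bundles $C^0$-close, to those of the model.

\begin{lema}\label{l.tangency}
For every $g\in\cV$ there are $x\in W^u_{loc}(p)$ near $x_*$ and a non-zero $v\in E^{uu}_x$ such that $g(x)\in W^s_{loc}(q)$ and $Dg(v)\in E^{ss}$.
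\end{lema}
\begin{proof}
Parametrize $x$ by its coordinates $(Y,X)=x_*+u/\Lambda$, and $v$ by its $Y$-component $(1,s)$. In the model, $W^s_{loc}(q)=\{Y=Y(q)\}$ and $E^{ss}=\{dY=0,\ dX_1=0\}$. Up to a linear isomorphism, the five required equations then read
$$(u_1^2-u_4,\ u_2,\ 2u_1,\ s,\ u_3)=0.$$
The left side is a local diffeomorphism at $(u,s)=0$. For $g$, extend $E^{ss}$ near $q$ so that it does not depend on $Y$. The corresponding equations are continuous, and are uniformly close to those of the model on a fixed small ball. They have a solution by the invariance of the Brouwer degree.
\end{proof}

\subsection{Return times must increase: property (H1)}
In this section $g\in\cV$, and $O\subset A$ is a trapping region. We assume for a contradiction that some $x\in O$ has its forward orbit $x_t=g^t(x)$ in $F$. Any such orbit lies in $A\cap\interior F'$, hence in the boxes, and satisfies $r<5.5$.

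\begin{lema}\label{l.gaps}
The orbit of $x$ visits $Q_*$ infinitely often, with bounded gaps.
\end{lema}
\begin{proof}
Otherwise $\omega(x)\subset O\cap F$ contains a point $x'$ whose forward orbit avoids $Q_*$. Let $\gamma\subset O$ be a short segment through $x'$ along which only $Y$ varies. Suppose that $g^t(\gamma)$ lies in the box of $g^t(x')$, and that its lifted chords satisfy $|\Delta W|\leq|\Delta Y|$. By~\eqref{e.cone}, the same inequality holds for $g^{t+1}(\gamma)$, and $r$ varies by less than $1$ along this curve. By separation, it lies in the box of $g^{t+1}(x')$. So~\eqref{e.cone} applies for all $t$, and $Y$ is unbounded on the iterates of $\gamma$. This is absurd.
\end{proof}

By the radial motion, $r(x_t)<1$ for all $t$. The orbit is therefore in the core, and $|b(x_t)|\leq\frac1{40}$ whenever $x_t\in Q_p$. Let $t_1<t_2<\cdots$ be the times of the visits to $Q_*$.

\begin{lema}\label{l.arc}
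For every large $i$, there is an arc $\gamma_i\subset O\cap\{r\leq3\}$ which joins $x_{t_i}$ to a point with $r=3$.
\end{lema}
\begin{proof}
Let $D\subset O$ be a small five-dimensional disc through $x$, parallel to the coordinates $(Y,X,w)$. If all its iterates were in $\{r<1\}$, they would stay in the core, in the same boxes and sheets as the orbit of $x$. This contradicts the volume expansion. So some $x_t$ is joined to $\{r=1\}$ by an arc of $O\cap\{r\leq1\}$.

Iterate this arc until the third following visit to $Q_*$. By separation and the radial motion, it follows the boxes of the orbit of $x$ and stays in $\{r\leq5+\eta\}$. Its endpoint reaches $r\geq4-\eta$. Cutting the arc at its first point with $r=3$ gives $\gamma_i$ for some $i$. In the same way, the image of $\gamma_i$ at time $t_{i+1}$ contains an arc $\gamma_{i+1}$.
\end{proof}

Let $m_i$ be the number of visits to $Q_p$ between $t_i$ and $t_{i+1}$. The next lemma contradicts lemma~\ref{l.gaps}, and so proves (H1).

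\begin{lema}\label{l.counter}
For every large $i$ one has $m_{i+1}>m_i$.
\end{lema}
\begin{proof}
Until time $t_{i+2}$, the iterates of $\gamma_i$ stay in $\{r\leq5+\eta\}$ and follow the boxes of the orbit of $x$. Lift $\alpha,\beta$ along each of them so that they belong to $[-\frac1{20},\frac1{20}]$ at $x_t$. When the box is $Q_p$, the function $b$ is continuous along the arc and close to $0$ at $x_t$, so it equals $\beta/2$. These lifted arcs are thus iterates of each other under the lift of $g$.

Follow the other endpoint. At time $t_i+1$ it has $\alpha=1$, up to an error $\eta$. The errors do not accumulate, because $\chi$ is constant near each integer. So, up to $\eta$, it has $\alpha=2^{m_i}$ at time $t_{i+1}$, and $\beta=2^{m_i}$ at time $t_{i+1}+1$. If $m_{i+1}\leq m_i$, it has $\beta=2^{m_i-m_{i+1}}\geq1$ at time $t_{i+2}$, again up to $\eta$. The arc then contains a point of $Q_*$ with $\beta=\frac12$. This point belongs to $O$ and not to $A$, a contradiction.
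\end{proof}

\subsection{A degenerate homoclinic orbit}
We turn to (H2). The \emph{itinerary} of an orbit is the sequence of letters of the boxes it visits.

\begin{prop}\label{p.homoclinic}
There is a dense set of smooth $g\in\cV$ with the following properties. They are stated in affine coordinates centered at $p$ and adapted to $E_1\oplus E_2\oplus E_3\oplus E_4$, which we write $((x_1,x_2),(x_3,x_4),x_5,\xi)$.
\begin{itemize}
\item[(a)] Near $p$, the map $g$ is a linear map $L$. For some $m\geq1$, the map $L^m$ acts on $E_1$ and $E_2$ as the scalars $\lambda^m$ and $\mu^m$.
\item[(b)] The core contains a homoclinic orbit of $p$ with itinerary $\cdots ppp*\bw\,ppp\cdots$, where the finite word $\bw$ contains neither $p$ nor $*$. On its two tails, in the linear domain, there are points $x^u\in E_1\oplus E_2$ and $x^s=g^\ell(x^u)\in E_3\oplus E_4$ such that, for small $x$,
\begin{equation}\label{e.transition}
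g^\ell(x^u+x)=x^s+(x_2,\ x_3,\ x_4,\ c\,x_5,\ x_1,\ T_0\xi).
\end{equation}
Here $c\neq0$ and $T_0$ is linear.
\item[(c)] The homoclinic points whose orbit lies in the core and which have the itinerary of $x^u$ form the union of a compact segment and a countable set.
\end{itemize}
\end{prop}

The points $x^u,x^s$ may be moved along the tails by multiples of $m$: the form~\eqref{e.transition} is restored by rescaling the axes.

\begin{proof}
We make five successive small perturbations.
\smallskip

\noindent\emph{Step 1.} By Franks' lemma we may assume that $g$ is smooth and satisfies (a). We may also assume that near $q$ it is a linear map $L_q$, whose rotation angle on $E^r_q$ is an irrational multiple of $\pi$.
\smallskip

\noindent\emph{Step 2: a connection from $q$ to $p$.} This is the blender argument of~\cite{BD}. Consider the $10^{-3}$-Lipschitz graphs over $\{|Y|\leq1\}$ which lie in the core and in $\{r\leq\frac1{10},\ |w|,|z|\leq1\}$. The local unstable manifold of $q$ is one of them. Given such a graph, choose $a_j$ within $\frac1{40}$ of one of its values of $X$. By (P3) and~\eqref{e.cone}, the image of its part in $Q_j$ contains another such graph.

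This gives a point $y\in W^u(q)$ whose negative iterates lie in $Q_q$, and whose forward orbit stays in $\{r\leq\frac1{10}\}$ with an itinerary $j_0j_1\cdots$ in $\{1,\dots,\nu\}$. In the part $r\leq\frac12$ of the core, the branches $p,1,\dots,\nu$ define a hyperbolic horseshoe conjugate to a full shift. So $y$ is a limit of points of $W^s(p)$ with itineraries $j_0\cdots j_k\,ppp\cdots$. The forward orbits of these points avoid $Q_q$. A small perturbation near $g^{-1}(y)$ thus puts that point in $W^u(q)\cap W^s(p)$.
\smallskip

\noindent\emph{Step 3: closing the cycle.} Apply lemma~\ref{l.tangency} and iterate forwards into the linear domain of $q$, which we take as origin. We get a point $x'$ of the stable space of $q$ and a vector $v'\in E^r_q\oplus E^z_q$. Let $y'\in E^u_q$ be a point of the connection of step 2 in this domain. The space $T_{y'}W^s(p)$ has dimension $10$, so it contains a non-zero vector $v''\in E^u_q\oplus E^w_q\oplus E^r_q$. By Franks' lemma we may assume that $v'$ and $v''$ have non-zero components in $E^r_q$.

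The directions of $L_q^kv'$ and $L_q^{-k}v''$ approach the plane $E^r_q$. Since the rotation is irrational, their angle tends to $0$ along a subsequence. The orbit of $x'+L_q^{-2k}y'$ reaches $y'+L_q^{2k}x'$ after $2k$ iterates. We compose $g$ with small local translations near $x'$ and $y'$, and apply Franks' lemma at the middle point of this orbit segment. This creates a homoclinic orbit of $p$ with the itinerary of (b), along which a vector of $E^{uu}$ is tangent to $W^s(p)$.
\smallskip

\noindent\emph{Step 4: the normal form.} Let $T$ be the derivative along this orbit between points of its two tails. There is a non-zero $v_1\in E_1$ with $Tv_1\in E_3\oplus E_4$. Perturb $T$ into general position subject to this condition. Gaussian elimination then gives $v_2,\dots,v_5$ such that:
\begin{itemize}
\item[--] the first two, four and five vectors $v_i$ are bases of $E_1$, of $E_1\oplus E_2$ and of $E_1\oplus E_2\oplus E_3$;
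\item[--] $Tv_2,Tv_3$ project to a basis of $E_1$;
\item[--] $Tv_4,Tv_5$ lie in $E_2\oplus E_3\oplus E_4$ and project to a basis of $E_2$;
\item[--] $Tv_1\notin E_4$.
\end{itemize}
Under backward iteration, $\langle v_3,v_4\rangle$, $\langle v_5\rangle$ and $T^{-1}E_4$ converge to $E_2$, $E_3$ and $E_4$. Under forward iteration, $\langle Tv_2,Tv_3\rangle$, $\langle Tv_4,Tv_5\rangle$ and $\langle Tv_1\rangle$ converge to $E_1$, $E_2$ and $E_3$. We apply Franks' lemma far along each tail and lengthen the transition, so that these subspaces become equal to their limits.

Since $L^m$ is scalar on $E_1$ and $E_2$, any element of $SL(E_1)\times SL(E_2)$ can be inserted as a product of many factors close to the identity along the forward tail. We use this to make $Tv_{i+1}$ parallel to $v_i$ for $1\leq i\leq4$. Finally we make $g$ affine near each point of the transition, and shrink the linear domain of $p$. Suitable multiples of the $v_i$ give the coordinates of (b).
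\smallskip

\noindent\emph{Step 5.} Take a small closed ball around $x^u$ where~\eqref{e.transition} holds. The homoclinic points considered in (c) which lie in this ball form its diameter in the direction $x_1$. All the orbits considered in (c) visit $Q_*$ exactly once. Perturb $g$ generically near $Q_*$, without changing it on the iterate of the ball which lies in $Q_*$. By the transversality theorem the remaining homoclinic orbits become transverse, and so they are countable.
\end{proof}

\subsection{Orbits with a prescribed itinerary}
We fix $g$ as in proposition~\ref{p.homoclinic}. From now on, constants denoted by $C$, and those implied by $O(\cdot)$, may depend on $g$ but not on the integer $k$ introduced below.

Conjugate $h$ by the shear which flattens the graph $W^u_{loc}(p)$. This gives a diffeomorphism $h_g$, $C^1$-close to $h$, which preserves $W^u_{loc}(p)$ and acts as $h$ on $(Y,X)$. Let $\Pi$ be the radial retraction of $X$ onto $\{r\leq7\}$. Let $\cW=\{r\leq7,\ |w|,|z|\leq\frac34\}$, with $\alpha,\beta\in\RR$. On the part of the lifted boxes where $W\in\cW$ we put
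$$\widehat g=\Pi\circ g\circ h_g^{-1}.$$
It takes values in $\CC\times\cW$, and satisfies~\eqref{e.cone} on all the boxes, including $\widetilde Q_*$.

For a sequence of letters $\omega=\omega_0\omega_1\cdots$, let $\Sigma(\omega)$ be the set of points whose $\widehat g$-orbit visits $\widetilde Q_{\omega_0},\widetilde Q_{\omega_1},\dots$ in this order. By the graph transform and~\eqref{e.cone}, $\Sigma(\omega)$ is the graph of a $1$-Lipschitz map $\cW\to\CC$. Sequences with a long common prefix give uniformly close graphs.

Near $p$ we write $\sy=(x_1,x_2)$, $\sx=(x_3,x_4)$ and $\st=(x_5,\xi)$. We use norms, close to the ambient ones, for which $L$ is a similarity on $E_1$ and $E_2$. We scale them so that $g=L$ on the ball of radius $100$. Move $x^u$ and $x^s$ far along the tails, into the ball of radius $\frac12$. The itinerary from $x^u$ to $x^s$ is then a word $\bu=p^a*\bw\,p^{a'}$ of length $\ell$, with $a$ large. For all $\omega$ beginning with $p^a$ we get:
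\begin{itemize}
\item[(E1)] Over $\{|\sx|,|\st|\leq3\}$, the set $\Sigma(\omega)$ is the graph of a $2$-Lipschitz function $\sy(\sx,\st)$ bounded by $20$.
\item[(E2)] A point of this graph with $|\sx|\geq\frac12$ reaches $r>1$ in at most $a$ iterates.
\end{itemize}
Property (E2) holds because a point which stays in the core and in $\widetilde Q_p$ during $a$ iterates is exponentially close to the local stable manifold of $p$.

Our itinerary has increasing return times, as lemma~\ref{l.counter} requires. Put
$$n_k=10mk,\qquad \omega^k=p^{n_k}\,\bu\,p^{n_{k+1}}\,\bu\cdots,\qquad\omega^\infty=ppp\cdots,\qquad\rho_k=k^{-3}.$$
For $k\leq\infty$ let $S_k=\Sigma(\omega^k)$, and let $\sy_k$ be the function given by (E1). For $k$ large,
\begin{equation}\label{e.flat}
|\sy_k|\leq C\rho_k^2\quad\text{and}\quad\Lip(\sy_k)\leq C\rho_k\quad\text{on }\{|\sx|\leq\rho_k,\ |\st|\leq1\}.
\end{equation}
Indeed, let $j$ be the largest integer with $\mu^j\rho_k\leq1$. Then $j\leq n_k$, and $L^j$ maps this part of $S_k$ into a graph as in (E1). This gives the bounds $20\lambda^{-j}$ and $C(\mu/\lambda)^j$, and we use $\lambda>\mu^2$.
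\medskip

We now take $h_g$ into account. Let $\Delta=\{\st=0,\ |\sx|\leq3,\ |\sy|\leq30\}$. Define $\Theta=g^{-a}\circ h_g\circ g^a$ near the small disc $g^{-a}(W^u_{loc}(p))\subset\Delta$, and extend it by the identity to a thin neighborhood of $\Delta$. This diffeomorphism preserves $\Delta$, and is the identity where $|\sx|\geq\frac12$. Suppose that $x$ is close to $\Delta$ and $\Theta(x)\in\Sigma(\bu\,\omega^k)$. Then, as long as $r\leq7$, the $g$-orbit of $x$ begins with the itinerary $p^a*$, and $g^{a+1}(x)=\widehat g^{\,a+1}(\Theta(x))$.

For small $\st$, the image under $\Theta$ of the slice with stable coordinate $\st$ is $C^1$-close to $\Delta$. By (E1) and the contraction principle, for each $|\sx|\leq1$ this slice contains a unique point $\Psi_k(\sx,\st)$ whose image under $\Theta$ lies in $\Sigma(\bu\,\omega^k)$ and has second coordinate $\sx$. The maps $\Psi_k$ are uniformly Lipschitz and converge uniformly to $\Psi_\infty$.

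Near $x^u$ we also use the explicit points
$$\Phi_k(x_1,x_4,\st,\theta)=x^u+(x_1,x_2,x_3,x_4,\st),\qquad\theta\in[0,1].$$
Here $(x_2,x_3)$ is $\theta$ times the value of $\sy_k$ at the coordinates $(\sx,\st)$ of the image~\eqref{e.transition}. These coordinates do not depend on $(x_2,x_3)$. For $\theta=1$ the image under $g^\ell$ lies in $S_k$, so the point belongs to the image of $\Psi_k$. Fix a small $\delta_0>0$ and put $x^+=\Phi_\infty(0,\delta_0,0,1)$.

\begin{lema}\label{l.path}
There is a polygonal path $\gamma$ in $\{|\sx|\leq1\}$, ending on $\{|\sx|=1\}$, such that $\Psi_\infty(\gamma,0)$ starts at $x^+$ and all its points have a forward iterate with $r>1$.
\end{lema}
\begin{proof}
The image $I$ of $\Psi_\infty(\cdot,0)$ is a topological disc. Its points which never reach $r>1$ form a compact set $I_0$. Their orbits stay in the core and have itinerary $\bu\,ppp\cdots$, so $I_0$ is the set described in proposition~\ref{p.homoclinic}(c). It misses $\partial I$ by (E2). It misses $x^+$, because $g^\ell(x^+)\in S_\infty$ has $\sx\neq0$. An arc in the interior of a disc does not disconnect it, and removing a countable set as well does not either. So the open subset $I\setminus I_0$ of $I$ is connected.
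\end{proof}

By compactness, all the points near $\Psi_\infty(\gamma,0)$ reach $r>1$ in a bounded time. We fix a small neighborhood $\cN$ of $x^s$ with three properties:
\begin{itemize}
\item[--] it is disjoint from the images of these points under $g^\ell$;
\item[--] it is disjoint from $g(\cN),\dots,g^\ell(\cN)$;
\item[--] $g^{a-\ell}(\cN)\subset Q_*\cap\{r<1\}$.
\end{itemize}

\begin{lema}\label{l.escape}
Let $k$ be large and let $x\in\cN$ satisfy one of the following conditions.
\begin{itemize}
\item[(i)] $x\in S_k$ and $|\sx|\geq\mu^{-n_k}$.
\item[(ii)] $L^{n_k}x$ is in the image of $\Psi_{k+1}$, and the orbit of $x$ reaches $r>1$ no later than the time of the second letter $*$ of $\omega^k$.
\end{itemize}
Then there is $n\leq Ck$ such that $x,\dots,g^n(x)$ are at distance at least $1/C$ from $F\setminus A'$, and $g^n(x)$ is at distance at least $1/C$ from $F$. In case (i) the orbit never returns to $\cN$. In case (ii) it can return only at time $n_k+\ell$.
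\end{lema}
\begin{proof}
In case (i), one has $|\sx|\geq1$ after at most $n_k$ iterates. By (E2), the orbit has $r>1$ at its first visit to $Q_*$, which occurs at time $n_k+a$. So in both cases the orbit avoids the support of $h_g$ after time $n_k+a$. Its lift therefore follows the itinerary $\omega^k$ until $r\geq5.5$. At that last step it differs from a point of a graph $\Sigma(\omega)$ at most in the coordinate $X$. By the radial motion this takes $O(k)$ iterates. The next iterate lies in a fixed compact set disjoint from $F$.

We check the inequalities defining $A'$, with a margin. Along the orbit $|w|,|z|\leq\frac12+\eta$. Also $|Y-c_j|\leq1/\Lambda$, since the next value of $Y$ has modulus less than $\frac34$. If $r<2-\eta$ at some time, then $r<1$ at all earlier times, and hence $|\alpha|,|\beta|\leq\eta$.

It remains to bound $\beta$ at the visits to $Q_*$. At the first two visits $|\beta|\leq\eta$. Consider three consecutive visits. Their two gaps contain $n'$ and $n''\geq n'+10$ letters $p$. Since $\chi$ is monotone and constant near the integers, we get successively:
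\begin{itemize}
\item[--] $\alpha\in[-\eta,1+\eta]$ just after the first visit;
\item[--] $\beta\in[-\eta,2^{n'}+\eta]$ just after the second visit;
\item[--] $\beta\in[-\eta,1+\eta]$ after $n'$ further letters $p$.
\end{itemize}
Each of the remaining letters $p$ gives $|\beta'|\leq\frac34|\beta|+\eta$, and gives $|\beta'|\leq\eta$ once $|\beta|\leq\frac15$. Ten letters are enough, so $|\beta|\leq\eta$ at the third visit.

Finally, suppose that $g^j(x)\in\cN$ with $j\geq1$. Then $j>\ell$, and $g^{j-\ell+a}(x)$ belongs to $Q_*\cap\{r<1\}$. This can only happen in case (ii), with $j=n_k+\ell$.
\end{proof}

\begin{obs}\label{r.central}
Suppose that $x\in\cN$ and $L^{n_k}x$ is close to $x^u$. Then the first $n_k+\ell$ iterates of $x$ stay near $p$ or near the homoclinic orbit. By the same arguments they are at distance at least $1/C$ from $F\setminus A'$, and only the last one can belong to $\cN$.
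\end{obs}

\subsection{A sequence of curves}
Let $J_k=[\frac1k-\rho_k,\frac1k+\rho_k]$. For an interval $J$, let $sJ$ be the concentric interval $s$ times as long. For large $k$ the intervals $2J_k$ are pairwise disjoint.

\begin{defi}
A \emph{$k$-curve} is a curve $\Gamma(t)=x^s+(\su(t),t,\xi(t))$, with $t\in J_k$ and $\su(t)\in E_1\oplus E_2$, such that:
\begin{itemize}
\item[--] $\su$ is $\frac1k$-Lipschitz, and is affine on $\frac12J_k$;
\item[--] $\xi$ is $1$-Lipschitz and bounded by $\frac1k$;
\item[--] both endpoints lie in $S_k$ and satisfy $\rho_k^3\leq|\sx|\leq\rho_k^{3/2}$.
\end{itemize}
\end{defi}

By~\eqref{e.flat}, $k$-curves exist for large $k$: take a curve in $S_k$ with $\xi=0$ and $\sx$ constant. A $k$-curve is almost parallel to the stable direction $x_5$. So a $C^1$-small change of $\su$ can give any prescribed shape to its image $n_k$ iterates later. We use this freedom to make the middle of the curve return as a $(k+1)$-curve, and to make the rest escape.

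\begin{lema}\label{l.curves}
Let $k$ be large and let $\Gamma_k(t)=x^s+(\su_k(t),t,\xi_k(t))$ be a $k$-curve. There are a $(k+1)$-curve $\Gamma_{k+1}$ and a $\frac Ck$-Lipschitz map $\sv_k\colon J_k\to E_1\oplus E_2$, equal to $\su_k$ at the endpoints, such that $\Gamma_k'(t)=x^s+(\sv_k(t),t,\xi_k(t))$ has the following properties.
\begin{itemize}
\item[(C1)] $g^{n_k+\ell}=g^\ell\circ L^{n_k}$ maps $\Gamma'_k(\frac14J_k)$ onto $\Gamma_{k+1}(J_{k+1})$, preserving the order of the parameters.
\item[(C2)] The part mapped onto $\Gamma_{k+1}(\frac12J_{k+1})$ is parametrized by the interval $J'_k$ of center $\frac1k$ and length $k\rho_{k+1}\lambda^{-n_k}$. On this interval the derivative of $\sv_k$ is $(\frac1k,0,0,0)$.
\item[(C3)] For $t\notin\interior(\frac14J_k)$, lemma~\ref{l.escape} applies to $\Gamma'_k(t)$. If its orbit returns to $\cN$, it does so at a point $x^s+x$ with $x_5\in\partial J_{k+1}$.
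\end{itemize}
\end{lema}
\begin{proof}
Write $n=n_k$. The stable coordinate $\st(t)$ of $L^n\Gamma'_k(t)$ does not depend on $\sv_k$. Its norm and its Lipschitz constant are $O(\sigma^n)$. We define $\sv_k$ on the right half of $J_k$. The left half is treated in the same way, with $x_1$ decreasing. Divide the right half into four intervals of length $\rho_k/4$. On the first three we prescribe $L^n\Gamma'_k(t)$, which determines $\sv_k(t)$.
\smallskip

\noindent\emph{First interval.} We take
$$L^n\Gamma'_k(t)=\Phi_{k+1}(x_1(t),\rho_{k+1}^2,\st(t),\theta(t)).$$
Starting from $\frac1{k+1}$, the coordinate $x_1$ first increases by $\rho_{k+1}/2$ at speed $\lambda^n/k$, with $\theta=0$. In the remaining time it increases affinely by another $\rho_{k+1}/2$, while $\theta$ increases affinely to $1$. The speed of $x_1$ is always at least $1$.

By~\eqref{e.transition}, the image under $g^\ell$ of this piece and its left counterpart is a graph $\Gamma_{k+1}$ over $J_{k+1}$. Its unstable part is $(\theta\,\sy_{k+1},\ \rho_{k+1}^2,\ c\,x_5(\st(t)))$. By~\eqref{e.flat}, this has Lipschitz constant $O(\rho_{k+1})$ as a function of $x_1$. It is affine on $\frac12J_{k+1}$, where $\theta=0$ and $t$ is an affine function of $x_1$. The component $\xi$ and its Lipschitz constant are $O(\sigma^n)$. At the endpoints $\theta=1$. So $\Gamma_{k+1}$ is a $(k+1)$-curve, and (C1) and (C2) hold.
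\smallskip

\noindent\emph{Second interval.} We keep $\theta=1$ and $x_1\in\partial J_{k+1}$, and let the argument $x_4$ increase affinely from $\rho_{k+1}^2$ to $\delta_0$. The images under $g^\ell$ lie in $S_{k+1}$ and have $|\sx|\geq\mu^{-n_{k+1}}$. By (E2) they reach $r>1$ no later than their next visit to $Q_*$. So $\Gamma_k'(t)$ satisfies condition (ii) of lemma~\ref{l.escape}, and a return to $\cN$ has the form stated in (C3).
\smallskip

\noindent\emph{Third interval.} The point just reached is in the image of $\Psi_{k+1}$, and tends to $x^+$ as $k\to\infty$. We continue with $L^n\Gamma'_k(t)=\Psi_{k+1}(\sx(t),\st(t))$. Here $\sx(t)$ runs at constant speed along a short segment to the origin of $\gamma$, and then along $\gamma$. These points are close to $\Psi_\infty(\gamma,0)$. So condition (ii) holds, and there is no return to $\cN$.
\smallskip

\noindent\emph{Fourth interval.} At the end of $\gamma$ one has $|\sx|=1$, and $\Theta$ is the identity there. The corresponding point $\Gamma'_k(t)$ therefore lies in $S_k$ and has $|\sx|=\mu^{-n}$. We join it to the endpoint of $\Gamma_k$ inside $S_k$. To do so, let $\sx$ follow at constant speed a path of length $O(\rho_k^{3/2})$ in the annulus $\mu^{-n}\leq|\sx|\leq\rho_k^{3/2}$, and let $\sy$ be given by $\sy_k$. These points satisfy condition (i).
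\smallskip

It remains to bound the Lipschitz constant of $\sv_k$. It is $O(1/k)$ on $J'_k$, and $O(\mu^{-n}/\rho_k)$ on the rest of the first three intervals. On the fourth it is $O(\rho_k^{1/2})$, by~\eqref{e.flat}.
\end{proof}

\subsection{The wandering open set: property (H2)}
Take $k_0$ large and a $k_0$-curve. Lemma~\ref{l.curves} gives curves $\Gamma_k,\Gamma'_k$ for all $k\geq k_0$. Extend $\sv_k-\su_k$ by zero outside $J_k$. It is affine on $J'_k$. Convolution with a very concentrated even kernel gives a smooth function $d_k$ such that:
\begin{itemize}
\item[--] $d_k$ is supported in $2J_k$, and $\|d_k\|_{C^1}\leq C/k$;
\item[--] $d_k$ is $e^{-k^2}$-close to $\sv_k-\su_k$, and equals it on $\frac12J'_k$.
\end{itemize}
The supports are disjoint, so $d=\sum_{k\geq k_0}d_k$ converges in the $C^1$-norm, and $\|d\|_{C^1}\leq C/k_0$. Fix a bump function $\psi$, independent of $k_0$, which equals $1$ near $x^s$ and has compact support in $\interior\cN$. Put
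$$H(x^s+x)=x^s+x+\psi(x^s+x)\,(d(x_5),0,0),\qquad g'=g\circ H.$$
The diffeomorphism $g'$ tends to $g$ in the $C^1$-topology as $k_0\to\infty$. The next proposition therefore gives (H2).

\begin{prop}\label{p.wandering}
For $k_0$ large, $g'$ has a wandering open set $B$ such that $(g')^j(B)\cap F\subset A'$ for all $j\geq0$, and such that the forward orbit of some point of $B$ stays in $F$.
\end{prop}
\begin{proof}
Consider a point
$$y=\Gamma_k(t)+(\delta_1,\delta_2,\delta_3,\delta_4,0,\delta_\xi),\qquad t\in J_k,$$
whose \emph{deviation} $(\delta_1,\dots,\delta_4,\delta_\xi)$ has norm at most $e^{-k^{3/2}}$. There are two cases.
\smallskip

\noindent\emph{Case 1: $t\notin\frac12J'_k$.} By (C1) and (C2), either (C3) applies to $\Gamma'_k(t)$, or this point is mapped to some $\Gamma_{k+1}(t')$ such that (C3) applies to $\Gamma'_{k+1}(t')$. Consider the $g$-orbit of $\Gamma'_k(t)$, with a jump from $\Gamma_{k+1}(t')$ to $\Gamma'_{k+1}(t')$ in the second situation. By lemma~\ref{l.escape} and remark~\ref{r.central}, it stays at distance at least $1/C$ from $F\setminus A'$. After $O(k)$ steps it is at distance at least $1/C$ from $F$.

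The map $H$ realizes the jumps from $\Gamma_i$ to $\Gamma'_i$, $i\geq k$, up to an error $e^{-k^2}$. Any other visit to $\cN$ occurs over an endpoint of some $J_i$, where $H$ moves points by at most $e^{-k^2}$. Since $g'$ is Lipschitz, the $g'$-orbit of $y$ follows this sequence within a distance $e^{Ck}e^{-k^{3/2}}$. For $k_0$ large, it therefore stays in $A'$ until it leaves $F$.
\smallskip

\noindent\emph{Case 2: $t\in\frac12J'_k$.} The length of $J'_k$ is at least $e^{-Ck}$, so $t'=t+k\delta_1$ belongs to $J'_k$. By (C2),
$$H(y)=\Gamma'_k(t')+\big(0,\ \delta_2,\ \delta_3,\ \delta_4,\ -k\delta_1,\ \delta_\xi+O(k|\delta_1|)\big).$$
By remark~\ref{r.central}, the next $n_k+\ell$ iterates stay in $A'$, and the return is $g^\ell\circ L^{n_k}(H(y))$. By~\eqref{e.transition}, its deviation from $\Gamma_{k+1}$ satisfies
\begin{gather*}
(\delta'_1,\delta'_2,\delta'_3,\delta'_4)=\big(\lambda^{n_k}\delta_2,\ \mu^{n_k}\delta_3,\ \mu^{n_k}\delta_4,\ -c\,k\,\sigma^{n_k}\delta_1\big),\\
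|\delta'_\xi|\leq C\sigma^{n_k}|\delta_\xi|+C|\delta'_4|.
\end{gather*}
\smallskip

The four numbers $\delta_i$ are permuted cyclically, and $n_{k+1}-n_k$ is constant. So four consecutive occurrences of case 2 multiply each $|\delta_i|$ by at most $Ck(\lambda\mu^2\sigma)^{n_k}$. By~\eqref{e.rates}, this factor is exponentially small in $k$. A single step multiplies the deviation by at most $e^{Ck}$. Together with the inequality for $\delta_\xi$, this gives constants $c_1,C_1>0$ with the following property: as long as case 2 occurs, the deviation at stage $k$ is at most $C_1e^{-c_1k^2}$ times the deviation at stage $k_0$. If the latter is small enough, the bound $e^{-k^{3/2}}$ holds at every stage.

For points with zero deviation, the return maps $\frac12J'_k$ onto $\frac14J_{k+1}$, which contains $\frac12J'_{k+1}$. By nested intervals, some point $\Gamma_{k_0}(t_*)$ is in case 2 at every stage. Its forward orbit stays in $F$.

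Let $B$ be a small open ball around this point. A point of $B$ either remains in case 2 forever, or at some stage falls in case 1 and leaves $F$ for good. In both situations its iterates in $F$ belong to $A'$. At positive times it meets the support of $\psi$ only at points $x^s+x$ with $x_5\in2J_k$ for some $k>k_0$. It therefore never returns to $B$.
\end{proof}

Properties (H1) and (H2) thus hold with $n=14$, and proposition~\ref{p.mechanism} gives the Main Theorem. Any dense $G_\delta$ subset of $\Diff^1(M)$ contains some $f\in\cU$ for which $\cC_f$ is an attractor, by (1). By (II) this attractor is not robustly transitive, which answers question~\ref{q.attractor}.

\end{document}
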